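\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
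\numberwithin{equation}{section}

\begin{document}

\title{Absolutely continuous spectrum of measure larger than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact interval of length at least $4$ is the spectrum
of a limit-periodic discrete Schr\"odinger operator with purely absolutely
continuous spectrum. This gives a negative answer to the question of Gan and
Kr\"uger whether the absolutely continuous spectrum has measure at most $4$.
We also show that purely absolutely continuous spectrum and a positive measure
set of discontinuities of the Lyapunov exponent occur together for a dense set
of limit-periodic potentials, and that the Lyapunov exponent can be
discontinuous at almost every point of an interval.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the size of the absolutely continuous spectrum of
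an ergodic Schr\"odinger operator $H_\omega$ on $\ell^2(\Z)$. Write $L(E)$ for
the Lyapunov exponent and $\cZ=\{E\in\R:\ L(E)=0\}$ for its zero set. An
inequality of Deift and Simon \cite{DS} bounds the Lebesgue measure of this set:
\be\label{eq:ds}
 |\cZ|\le 4.
\ee
The Ishii--Pastur--Kotani theorem (see \cite{D}) states that for almost every $\omega$
\be\label{eq:kotani}
 \sigma_\ac(H_\omega)=\{E:\ |\cZ\cap(E-\eps,E+\eps)|>0\text{ for all }\eps>0\}.
\ee
Gan and Kr\"uger \cite{GK} asked whether one always has, almost surely,
\be\label{eq:question}
 |\sigma_\ac(H_\omega)|\le 4.
\ee
This would follow if $\cZ$ were closed, and they showed that it need not be.
Their main theorem (see also \cite{DGK}) provides a limit-periodic potential
whose spectrum contains $[-4,4]$ and for which $\cZ$ is residual in $[-4,4]$.
It gives no lower bound on $|\cZ|$, and hence no absolutely continuous spectrum.
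We will show that \eqref{eq:question} is false, and remains false if $4$ is
replaced by any other constant.

Our setting is the following. An \emph{odometer} is an inverse limit
$\Omega=\varprojlim\Z/n_k\Z$, where $n_1<n_2<\dots$ and $n_k\mid n_{k+1}$,
together with the map $T\omega=\omega+1$ and the Haar measure $\mu$. Given
$f\in C(\Omega,\R)$, let $H_\omega=\Delta+V_\omega$, where
$\Delta\psi(n)=\psi(n+1)+\psi(n-1)$ and $V_\omega(n)=f(T^n\omega)$. Put
\be
 A_n(E,V)=\begin{pmatrix}E-V(n-1)&-1\\1&0\end{pmatrix}\cdots
 \begin{pmatrix}E-V(0)&-1\\1&0\end{pmatrix}
\ee
and
\be\label{eq:L}
 L(E)=\inf_{n\ge1}\frac1n\int_\Omega\log\|A_n(E,V_\omega)\|\,d\mu(\omega).
\ee

\begin{theorem}\label{thm:main}
 Let $\Omega$ be an odometer, $I$ a compact interval with $|I|>4$, and $\eps>0$.
 There is $f\in C(\Omega,\R)$ with the following properties.
 \begin{enumerate}
 \item[(a)] $\sigma(H_\omega)=\sigma_\ac(H_\omega)=I$ for every $\omega$.
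 \item[(b)] $H_\omega$ has purely absolutely continuous spectrum for almost every $\omega$.
 \item[(c)] $\cZ$ is a dense $G_\delta$ subset of $I$ which has positive measure in
 every subinterval of $I$, and $|\cZ|<\eps$.
 \item[(d)] The set of discontinuities of $L$ is $I\setminus\cZ$.
 \end{enumerate}
\end{theorem}

For $I=[-4,4]$ this contains the theorem of Gan and Kr\"uger. The range of
intervals cannot be enlarged.

\begin{corollary}
 A compact interval $I$ is the spectrum of a limit-periodic Schr\"odinger operator
 with purely absolutely continuous spectrum if and only if $|I|\ge4$.
\end{corollary}

\begin{proof}
 Use Theorem~\ref{thm:main} if $|I|>4$ and a constant potential if $|I|=4$.
 Conversely, let $H=\Delta+V$, let $\varphi$ be the normalized indicator function of
 $\{1,\dots,N\}$, and let $\psi(n)=(-1)^n\varphi(n)$. Then
 $\langle\varphi,H\varphi\rangle-\langle\psi,H\psi\rangle=4-4/N$, so
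 $\diam\sigma(H)\ge4$.
\end{proof}

We do not know whether (b) can be achieved for every $\omega$. Our proof does
not exclude a singular component for a null set of $\omega$.

\bigskip

Let us compare this with earlier work. The bound \eqref{eq:ds} was extended to
non-ergodic operators by Poltoratski and Remling \cite{PR} and by Shamis and Sodin
\cite{SS}. These results bound the essential support of the absolutely continuous
part, and Theorem~\ref{thm:main} shows that they do not pass to its essential
closure. Limit-periodic operators without spectral gaps were found by P\"oschel
\cite{P}, but his examples have pure point spectrum. The absolutely continuous
examples of \cite{AS,DG,F} have Cantor spectrum. Discontinuity of $L$ in the
energy goes back to Johnson \cite{J} in the continuum, and Xu and Zhang \cite{XZ}
recently obtained it for quasi-periodic Gevrey potentials.

\bigskip

Two ideas in the proof are borrowed. From \cite{GK} we take the creation of new
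spectrum by a change of the potential on a small fraction of a long period. From
Avila \cite{A15} we take the slow passage through a family of periodic potentials,
which does little harm to the energies common to all their spectra. To these we
add small perturbations with a prescribed energy dependent phase
(Lemma~\ref{lem:phase}). They allow us to move some bands across the gaps while
the neighboring bands stay in place.

\section{Limit-periodic sampling functions and further results}\label{sec:lp}

We fix an odometer $\Omega$ and put $\cN=\{n_1,n_2,\dots\}$. A \emph{word} of length
$p$ is a vector $v\in\R^p$, which we identify with a $p$ periodic potential.
If $p\in\cN$, we also identify it with the sampling function
$\omega\mapsto v(\omega\bmod p)$. These functions are dense in $C(\Omega,\R)$, so
all $V_\omega$ are limit-periodic. Conversely, the hull of any aperiodic
limit-periodic potential is an odometer, see \cite{DF}. The spectrum
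$\Sigma_f=\sigma(H_\omega)$ is independent of $\omega$, and by a theorem of Last and
Simon \cite{LS} so is $\sigma_\ac(H_\omega)$.

We write $vw$ for concatenation, $v^N$ for $N$ copies of $v$, $v+t$ for the addition
of a constant, and $\|v\|$ for the supremum norm. Let $A(E,v)=A_p(E,v)$,
$D(E,v)=\tr A(E,v)$, and
$$
 \cE(v)=\{E:\ |D(E,v)|<2\},\qquad \cB(v)=\{E:\ |D(E,v)|=2\}.
$$
Note that $A(E,v+t)=A(E-t,v)$. We will use the following standard facts from
Floquet theory, see \cite{DF} and \cite[Chapter~7]{T}.
\begin{enumerate}
\item $\cB(v)$ is finite, and $\sigma(v):=\sigma(\Delta+v)=\cE(v)\cup\cB(v)$ is
 the closure of $\cE(v)$. The Lyapunov exponent $L_v$ is continuous and vanishes
 exactly on $\sigma(v)$.
\item For $E\in\cE(v)$ we have $A(E,v)=PR_\theta P^{-1}$, where $R_\theta$ is the
 rotation by $\theta=\theta(E,v)\in(0,2\pi)$ and $P=P(E,v)\in\SL$ is upper
 triangular with positive diagonal. Both are unique and depend smoothly on the
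 matrix $A(E,v)$. Moreover, $\theta'=\partial_E\theta\ne0$.
\item The spectral measure of $\Delta+v$ at the site $n$ and the density of states
 measure $\nu_v$ are absolutely continuous. Their densities on $\cE(v)$ are
 \be\label{eq:rho}
  \rho_v(n,E)=\frac1{2\pi}\|(1,0)A_n(E,v)P(E,v)\|^2,\qquad
  \frac{d\nu_v}{dE}=\frac1p\sum_{n=0}^{p-1}\rho_v(n,E)=\frac{|\theta'|}{\pi p}.
 \ee
\end{enumerate}
For $p\in\cN$ we regard $\rho_v$ as a function in $L^1(\Omega\times\R)$ of norm one.

\bigskip

The construction behind Theorem~\ref{thm:main} yields two more results. The first
strengthens the theorem in \cite{GK} that a dense set of limit-periodic potentials
has a Lyapunov exponent with at least one discontinuity.

\begin{theorem}\label{thm:dense}
 For a dense set of $f\in C(\Omega,\R)$, the spectrum has nonempty interior and is
 purely absolutely continuous for almost every $\omega$, while $L$ is discontinuous
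 on a set of positive measure.
\end{theorem}

If one gives up the absolutely continuous spectrum, the discontinuities can have
full measure in the spectrum.

\begin{theorem}\label{thm:ae}
 For every compact interval $I$ with $|I|>4$ there is $f\in C(\Omega,\R)$ such that
 $\Sigma_f=I$ and $L$ is discontinuous at almost every $E\in I$.
\end{theorem}

We close this section with three facts needed in the proofs.

\begin{lemma}\label{lem:usc}
 $\cZ$ is a $G_\delta$ subset of $\Sigma_f$. If it is dense in $\Sigma_f$, then the
 set of discontinuities of $L$ is $\Sigma_f\setminus\cZ$.
\end{lemma}

\begin{proof}
 $L$ is positive and continuous off $\Sigma_f$. By \eqref{eq:L} it is nonnegative
 and upper semicontinuous. So the sets $\{L<1/k\}$ are open, and $L$ is continuous
 at its zeros. It is discontinuous at every other limit point of $\cZ$.
\end{proof}

\begin{lemma}\label{lem:thin}
 For every $\eps>0$, the words $v$ with length in $\cN$ and $|\sigma(v)|<\eps$ are
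 dense in $C(\Omega,\R)$.
\end{lemma}

\begin{proof}
 Avila \cite{A09} proved that $|\Sigma_f|=0$ for generic $f\in C(\Omega,\R)$.
 Approximate such an $f$ by $v$, and use that $\sigma(v)$ lies in the
 $\|f-v\|$-neighborhood of $\Sigma_f$.
\end{proof}

The next lemma is a form of a semicontinuity result of Avila and Damanik \cite{AD}.

\begin{lemma}\label{lem:stable}
 Let $v$ be a word with length in $\cN$ and $\eps>0$. If $f\in C(\Omega,\R)$ and
 $\|f-v\|_{L^1}$ is small enough, then $|\cZ_f\setminus\sigma(v)|<\eps$, and each
 component of $\sigma(v)$ contains a point where $L_f<\eps$.
\end{lemma}

\begin{proof}
 Denote by $k_f$ the integrated density of states. If $f\le g$, then $k_f\ge k_g$,
 and a comparison of first moments gives $\int(k_f-k_g)\,dE=\int(g-f)\,d\mu$.
 Comparing both $f$ and $v$ with $\max(f,v)$, we get
 $\|k_f-k_v\|_{L^1}\le\|f-v\|_{L^1}$. By the Thouless formula
 $L_f(E)=\int\log|t-E|\,dk_f(t)$, the function $(L_f-L_v)/\pi$ is the Hilbert
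 transform of $k_f-k_v$. Since $|k_f-k_v|\le1$,
 $$
  \|L_f-L_v\|_{L^2(\R)}=\pi\|k_f-k_v\|_{L^2(\R)}\le\pi\|f-v\|_{L^1}^{1/2}.
 $$
 Both claims follow from Chebyshev's inequality, because $L_v$ vanishes exactly on
 $\sigma(v)$ and $|\{0<L_v<c\}|\to0$ as $c\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $S$ be a finite union of nondegenerate compact intervals, and put
$E_-=\min S$, $E_+=\max S$, and $I_0=(E_-,E_+)$. For Theorem~\ref{thm:main} we will
take $S=I$.

\begin{definition}
 Let $p\in\cN$, let $\cF\subseteq\R^p$ be open and connected, let $v\in\cF$, and let
 $K\subseteq\R$ be compact, possibly empty. We call $(\cF,v,K)$ \emph{admissible} if
 \begin{enumerate}
 \item[(A1)] $K\subseteq\cE(w)$ and $\sigma(w)\subseteq I_0$ for all $w\in\cF$;
 \item[(A2)] every $E\in S\cap I_0$ lies in $\sigma(w)$ for some $w\in\cF$.
 \end{enumerate}
\end{definition}

Here $v$ is the current approximant, $\cF$ is a supply of words for filling its gaps,
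and $K$ is the part of its spectrum that we intend to preserve. The inductive step
is the following.

\begin{proposition}\label{prop:step}
 Let $(\cF,v,K)$ be admissible and $\delta>0$. There is an admissible triple
 $(\cF',v',K')$ of larger period such that
 \begin{enumerate}
 \item[(i)] $\diam\cF'\le\delta$ and $\|v'-v\|\le\diam\cF+\delta$;
 \item[(ii)] $\|v'-v\|_{L^1(\Omega)}\le\delta$;
 \item[(iii)] $\|(\rho_v1_K-\rho_{v'}1_{K'})_+\|_{L^1(\Omega\times\R)}\le\delta$;
 \item[(iv)] $1-\nu_{v'}(K')\le\frac56(1-\nu_v(K))+\delta$.
 \end{enumerate}
\end{proposition}

We first derive Theorem~\ref{thm:main} from this proposition.

\begin{lemma}\label{lem:limit}
 Let $(\cF_0,v_0,K_0)$ be admissible and $\delta>0$. There is $f\in C(\Omega,\R)$ with
 $$
  \|f-v_0\|\le\diam\cF_0+2\delta,\qquad\|f-v_0\|_{L^1}\le\delta,\qquad
  S\subseteq\Sigma_f\subseteq[E_-,E_+],
 $$
 such that $H_\omega$ has purely absolutely continuous spectrum for almost every $\omega$.
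\end{lemma}

\begin{proof}
 Obtain $(\cF_k,v_k,K_k)$ from its predecessor by Proposition~\ref{prop:step} with
 $2^{-k}\delta$. By (i) and (ii), $v_k$ converges uniformly to some $f$ satisfying
 the two norm bounds. We have $\sigma(v_k)\subseteq I_0$, and (A2) gives
 $\dist(E,\sigma(v_k))\le\diam\cF_k$ for $E\in S$. This proves the inclusions.

 Put $g_k=\rho_{v_k}1_{K_k}$, so that $\|g_k\|_1=\nu_{v_k}(K_k)\le1$. By (iii),
 $$
  \|g_k-g_{k-1}\|_1=2\|(g_{k-1}-g_k)_+\|_1+\|g_k\|_1-\|g_{k-1}\|_1
 $$
 is summable. By (iv), $\|\rho_{v_k}-g_k\|_1=1-\nu_{v_k}(K_k)\to0$. Hence $\rho_{v_k}$
 converges in $L^1(\Omega\times\R)$, and along a subsequence
 $\rho_{v_k}(\omega,\cdot)$ converges in $L^1(\R)$ for almost every $\omega$.
 The measures $\rho_{v_k}(\omega,E)\,dE$ converge weakly to the spectral measure of
 $H_\omega$ at the site $0$, which is therefore absolutely continuous for almost every
 $\omega$. As $\mu$ is $T$-invariant, the same holds at all sites.
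\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Take $S=I$. Since $|I|>4$, Lemma~\ref{lem:thin} gives a nearly constant word $v_0$ of
 length $p\in\cN$ with $\sigma(v_0)\subseteq I_0$ and $|\sigma(v_0)|<\eps/2$. The set
 $\cF_0=\{w\in\R^p:\ \sigma(w)\subseteq I_0\}$ is open and convex, and the spectra of
 its constant words cover $I_0$. Thus $(\cF_0,v_0,\emptyset)$ is admissible.

 Lemma~\ref{lem:limit} yields $f$ with $\Sigma_f=I$ and (b). Then (a) follows, since
 $\sigma_\ac(H_\omega)$ does not depend on $\omega$. By \eqref{eq:kotani}, $\cZ$ has
 positive measure in every subinterval of $I$. By Lemma~\ref{lem:stable},
 $|\cZ|<\eps$ if $\delta$ is small. Lemma~\ref{lem:usc} gives the remaining claims.
\end{proof}

The rest of this section proves Proposition~\ref{prop:step}. Roughly,
$v'=Bv^MBv^M$ with $M$ very large, where the \emph{barrier} $B$ travels slowly through
$\cF$. Small shifts inside $B$ will sweep the gaps of $v$. Inside the bands of $v$,
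the two stretches $v^M$ create two interlacing families of bands. We keep one family
in place, which gives the gain in (iv), and use the other to sweep the gaps between
the members of the first.

\subsection{Preliminaries on transfer matrices}

Identify $\R^2$ with $\C$ and write a real $2\times2$ matrix as
$gz=a(g)z+b(g)\bar z$. Then $\det g=|a|^2-|b|^2$, $\|g\|=|a|+|b|$, $\tr g=2\re a$, and
\be\label{eq:prod}
 a(gh)=a(g)a(h)+b(g)\overline{b(h)}.
\ee
In particular, if $g\in\SL$ and $a(g)=\sqrt\lambda\,\E^{i\alpha}$, then $\lambda\ge1$, and
for rotations $R_x$, $R_{x'}$ we have
\be\label{eq:trace}
 \tfrac12\tr(R_{x'}\,g\,R_x\,g)=\lambda\cos(x+x'+2\alpha)+(\lambda-1)\cos(x'-x).
\ee
For a path $g(s)$ in $\SL$, let $\wind(g)$ be the increment of a continuous branch of
$\arg a(g(s))$. By \eqref{eq:prod}, $a(gh)/(a(g)a(h))$ has positive real part. Hence
\be\label{eq:wind}
 |\wind(gh)-\wind(g)-\wind(h)|<\pi.
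\ee
Since $a(h^{-1})=\overline{a(h)}$, conjugation by a path changes $\wind$ by less than
$2\pi$. If $|\wind(g)|\ge\pi$, then $\tr g(s)=0$ for some $s$.

The first lemma is the lowest order case of the slow deformation estimate in
\cite{A15}, which comes from Fayad and Krikorian \cite{FK}.

\begin{lemma}\label{lem:slow}
 Let $w:[0,1]\to\R^p$ be smooth, and let $K$ be compact with $K\subseteq\cE(w(t))$ for
 all $t$. Let $r_N$ be the concatenation $w(\frac1N)w(\frac2N)\cdots w(1)$. Then,
 uniformly on $K$,
 $$
  \|P(E,w(1))^{-1}A(E,r_N)P(E,w(0))\|=1+O(1/N).
 $$
\end{lemma}

\begin{proof}
 Let $P_j$ and $\theta_j$ correspond to $w(j/N)$, take $|z_0|=1$, and set
 $z_j=R_{\theta_j}P_j^{-1}P_{j-1}z_{j-1}$. We have $P_j^{-1}P_{j-1}=\Id+O(1/N)$, so
 the $z_j$ are bounded. Also $b(P_j^{-1}P_{j-1})=\beta(j/N)/N+O(N^{-2})$ with a smooth
 function $\beta$. Thus
 \begin{align*}
  |z_j|^2-|z_{j-1}|^2&=\tfrac2N\re\big(\overline{\beta(j/N)}\,z_{j-1}^2\big)+O(N^{-2}),\\
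  z_j^2-z_{j-1}^2&=(\E^{2i\theta_j}-1)z_{j-1}^2+O(N^{-1}).
 \end{align*}
 The numbers $c_j=\overline{\beta(j/N)}/(\E^{2i\theta_j}-1)$ are bounded and
 $c_j-c_{j-1}=O(1/N)$. Summation by parts gives
 $|z_N|^2-1=\frac2N\re\sum_jc_j(z_j^2-z_{j-1}^2)+O(1/N)=O(1/N)$.
\end{proof}

In the next lemma it is essential that the constants do not depend on the words.

\begin{lemma}\label{lem:boole}
 Let $u,w$ be words of length at least $2$, and let $t\ge1$. Outside finitely many open
 intervals of total length at most $16/t$, we have
 $$
  \|A(E,u)\|\,\|A(E,w)\|\le8t\,\|A(E,uw)\|.
 $$
\end{lemma}

\begin{proof}
 Place $u$ on $[1,m]$ and $w$ on $[m+1,l]$. Let $H_{[i,j]}$ be the restriction of the
 operator to $[i,j]$, and let $\Pi_i^j=\det(E-H_{[i,j]})$, with $\Pi_i^{i-1}=1$. Let
 $i\in\{1,2\}$ and $j\in\{l-1,l\}$. Up to sign, the entries of $A(E,u)$ are
 $\Pi_i^m,\Pi_i^{m-1}$, those of $A(E,w)$ are $\Pi_{m+1}^j,\Pi_{m+2}^j$, and those of
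 $A(E,uw)$ are
 $$
  \Pi_i^j=\Pi_i^m\Pi_{m+1}^j-\Pi_i^{m-1}\Pi_{m+2}^j.
 $$
 The quotients $\Pi_i^{m-1}\Pi_{m+1}^j/\Pi_i^j$ and $\Pi_i^m\Pi_{m+2}^j/\Pi_i^j$ are
 diagonal entries of $(E-H_{[i,j]})^{-1}$. Hence they are Cauchy transforms of finitely
 supported probability measures. By Boole's equality \cite{B}, such a transform exceeds
 $t$ in modulus on a set of measure $2/t$.

 Remove these eight sets. Then the two terms in the formula for $\Pi_i^j$ have a product
 of modulus at most $t^2|\Pi_i^j|^2$, so each has modulus at most $(t+1)|\Pi_i^j|$.
 Therefore any entry of $A(E,u)$ times any entry of $A(E,w)$ is bounded by
 $2t\|A(E,uw)\|$. Finally, the norm of a $2\times2$ matrix is at most twice the largest
 modulus of an entry.
\end{proof}

\begin{lemma}\label{lem:local}
 If the restriction of $H=\Delta+V$ to any $\ell$ consecutive sites has spectrum in
 $[c_-,c_+]$, then $\sigma(H)\subseteq[c_--2/\ell,c_++2/\ell]$.
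\end{lemma}

\begin{proof}
 There are $\ell$ partitions of $\Z$ into blocks of $\ell$ consecutive sites. The average
 of the corresponding direct sums of restrictions is $H-\Delta/\ell$.
\end{proof}

\subsection{Words with a prescribed phase}

We extend the notation of Section~\ref{sec:lp} to the gaps. For $E\notin\sigma(v)$ write
$A(E,v)=\pm PR_\theta P^{-1}$ with $\theta>0$ and $P\in\SL$, where for these energies
$R_x$ stands for $\operatorname{diag}(\E^x,\E^{-x})$. Given a compact set
$X\subseteq\R\setminus\cB(v)$, we fix any choice of $P$ that is smooth near
$X\times\{v\}$. In bands and gaps alike, $R_xR_y=R_{x+y}$, and
$\|R_x\|\|R_y\|=\|R_{x+y}\|$ for $x,y\ge0$. For a word $w$, put
$$
 [w]_v=P(E,v)^{-1}A(E,w)P(E,v).
$$

\begin{lemma}\label{lem:phase}
 Let $v$ be a word, $X\subseteq\R\setminus\cB(v)$ a compact set, $\Lambda$ a compact metric
 space, $\chi\in C(\Lambda\times X,\R)$, and $0<\kappa<\frac12$. There are
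 $\Theta\in C(X,\R)$ with $\Theta+\chi>0$ and a continuous family of words $q(\tau)$,
 $\tau\in\Lambda$, of a common length, each a concatenation of words $v+t$ with
 $0<t<\kappa$, such that
 \be\label{eq:phase}
  \|[q(\tau)]_v-R_{\Theta(E)+\chi(\tau,E)}\|\le\kappa\|R_{\Theta(E)+\chi(\tau,E)}\|,
  \qquad\tau\in\Lambda,\ E\in X.
 \ee
 If $\chi(\cdot,E)=0$, then $|\wind A(E,q(\cdot))|<3\pi$ along every path in $\Lambda$.
\end{lemma}

\begin{proof}
 Let $\eta<\min(\kappa,\dist(X,\cB(v)))$ be small. We claim that the functions
 $\theta'(\cdot-t)$, $0<t<\eta$, span a dense subspace of $C(X,\R)$. The function
 $F=D'/\sqrt{D^2-4}$ has a branch that is analytic in the upper half-plane and continues
 analytically across $\R\setminus\cB(v)$. It is also analytic at infinity, with
 $F(z)=p/z+O(z^{-2})$. On $\R\setminus\cB(v)$ we have $\theta'=cF$, where $c$ is locally
 constant and $c^4=1$. Suppose that a signed measure $\vartheta$ on $X$ annihilates all
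 the functions $\theta'(\cdot-t)$. Then
 $$
  \Psi(z)=\int F(E+z)c(E)\,d\vartheta(E)
 $$
 vanishes on $(-\eta,0)$, and hence in the upper half-plane. If
 $m_k=\int E^kc\,d\vartheta$ were the first nonzero moment of $c\,d\vartheta$, Taylor
 expansion would give $\Psi(z)=(-1)^kp\,m_kz^{-k-1}+O(z^{-k-2})$ at infinity. So all
 moments vanish and $\vartheta=0$. This proves the claim.

 By the claim and a partition of unity on $\Lambda$, there are $m\ge1$, points
 $0<t_1<\dots<t_m<\eta$, and $h_i\in C(\Lambda,\R)$ with
 $$
  \Big|\sum_{i=1}^m h_i(\tau)\theta'(E-t_i)-\chi(\tau,E)\Big|<\eta\quad\text{on }\Lambda\times X.
 $$
 For a large even $N$, put $s_i=t_i-h_i(\tau)/N$ and
 $$
  q(\tau)=(v+s_1)^N\cdots(v+s_m)^N,\qquad\Theta(E)=N\sum_{i=1}^m\theta(E-t_i).
 $$
 If $N$ is large, then $0<s_1<\dots<s_m<\eta$ and $\Theta+\chi>0$, and the positive numbers
 $x_i=N\theta(E-s_i)$ satisfy $|\sum x_i-\Theta-\chi|<2\eta$. With $s_0=s_{m+1}=0$ and
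 $G_i=P(E-s_{i+1})^{-1}P(E-s_i)$, we have
 $$
  [q(\tau)]_v=G_mR_{x_m}G_{m-1}\cdots G_1R_{x_1}G_0.
 $$
 Because $s_1,\dots,s_m$ increase, $\sum\|G_i-\Id\|\le C\eta$ with $C$ independent of
 $\eta$, $m$, and $N$. So the product differs from $R_{\sum x_i}$ by at most
 $(\E^{C\eta}-1)\|R_{\sum x_i}\|$. This gives \eqref{eq:phase} for small $\eta$.

 If $\chi(\cdot,E)=0$, then \eqref{eq:phase} implies
 $|a([q(\tau)]_v)-a(R_\Theta)|<|a(R_\Theta)|$. Hence $[q]_v$ winds by less than $\pi$,
 and conjugation adds less than $2\pi$.
\end{proof}

We call such a family $q$ a \emph{corrector} for $v$ of accuracy $\kappa$. As a first
application, we hide a shift of the potential from a given set of energies.

\begin{lemma}\label{lem:hide}
 Let $w$ be a word, $X\subseteq\R\setminus\cB(w)$ a compact set, and $\kappa>0$. There is
 $\eta>0$ with the following property. Let $\|u-w\|\le\eta$ and $|h|\le2\eta$, let $N$ be
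 even, let $J$ be a compact set disjoint from $X\cup\cB(u)$, and let $\kappa'>0$. Then there
 is a corrector $q(s)$, $s\in[0,1]$, for $u$ of accuracy at most $\kappa'$ such that
 $x(s)=(u+sh)^Nq(s)$ satisfies
 \begin{align}
  \|A(E,x(s))-A(E,x(0))\|&\le\kappa\|A(E,x(0))\|,&&E\in X,\label{eq:hide1}\\
  \|[x(0)]_u\|&\le1+\kappa',&&E\in X\cap\cE(u).\label{eq:hide2}
 \end{align}
 For $E\in J$ we have $|\wind A(E,q(\cdot))|<3\pi$ on every subinterval of $[0,1]$.
\end{lemma}

\begin{proof}
 For small $\eta$, the $2\eta$-neighborhood of $X$ avoids $\cB(u)$, and there $P(\cdot,u)$ is
 bounded and Lipschitz uniformly in $u$. Apply Lemma~\ref{lem:phase} to $u$ and $X\cup J$,
 with accuracy $\min(\eta,\kappa')$ and
 $$
  \chi(s,E)=N\theta(E,u)-N\theta(E-sh,u)\text{ on }X,\qquad\chi=0\text{ on }J.
 $$
 The last two claims are immediate. For $E\in X$ we have
 $[(u+sh)^N]_u=GR_{N\theta(E-sh,u)}G^{-1}$ with $G=\Id+O(\eta)$. Therefore
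 $\|[x(s)]_u-R\|\le C\eta\|R\|$, where $R=R_{\Theta(E)+N\theta(E,u)}$ is independent of $s$
 and $C$ depends only on $w$ and $X$. This gives \eqref{eq:hide1} for small $\eta$.
\end{proof}

\subsection{Construction of the barrier}

Fix an admissible triple $(\cF,v,K)$ of period $p$, and let $0<\delta<\frac1{10}$. It
suffices to prove (i)--(iv) with $11\delta$ in place of $\delta$. We also fix
$0<\kappa<\frac1{10}$ with $(1+\kappa)^3\le1+\delta$. Two more smallness conditions on
$\kappa$ will appear below; both involve only $\delta$.

By (A1), $\cF$ is bounded. By (A2), its closure therefore contains words $w_\pm$ with
$E_\pm\in\sigma(w_\pm)$. Choose finite unions of compact intervals $Y$ and $Y^+$ with
$$
 Y\subseteq\operatorname{int}Y^+,\qquad Y^+\subseteq\cE(v),\qquad
 Y\cap\cB(w_\pm)=\emptyset,\qquad\nu_v(Y)>1-\delta.
$$
For each $j\ge1$, choose $t_j\ge1$ so that subsets of $Y$ of Lebesgue measure at most $33/t_j$
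have $\nu_v$-measure at most $2^{-j}\delta$. Put
$$
 \kappa_j=\frac{\kappa}{128\,t_j^2\max_{E\in Y}\|P(E,v)\|^4}.
$$

\smallskip\noindent\emph{Energy windows.}
Let $\eta$ be given by Lemma~\ref{lem:hide} for $(w_+,Y,\kappa_1)$. Choose $u_1\in\cF$ with
$\|u_1-w_+\|\le\min(\eta,\delta)$ and $\max\sigma(u_1)>\max\sigma(v)$. Put
$$
 \eta_1=E_+-\max\sigma(u_1),\qquad h_1=2\eta_1,\qquad J_1=[E_+-\eta_1/2,E_+],\qquad X_1=Y.
$$
Note that $0<\eta_1\le\min(\eta,\delta)$. Starting from $(w_-,Y,\kappa_2)$, define
symmetrically $u_2$, $\eta_2$, $h_2=-2\eta_2$, $J_2=[E_-,E_-+\eta_2/2]$, and $X_2=Y$.

Since $\cF$ is open, adding small constants shows that (A2) holds with $\cE(w)$ in place of
$\sigma(w)$. So the compact set
$S\cap[E_-+\eta_2/2,E_+-\eta_1/2]\setminus\operatorname{int}Y^+$ is covered by compact
intervals $J_3,\dots,J_n$ with $J_j\subseteq\cE(u_j)\setminus Y$ for some $u_j\in\cF$. After
subdividing, we may assume that $J_j\cap\cB(v)$ is empty or consists of one endpoint of
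$J_j$. Thus
\be\label{eq:cover}
 S\subseteq Y^+\cup J_1\cup\dots\cup J_n.
\ee
For $j\ge3$, let $X_j$ be obtained from $Y$ by removing open intervals of total length at
most $1/t_j$ around the points of $\cB(u_j)$.

\smallskip\noindent\emph{Shifts.}
Put $u_0=u_{n+1}=v$ and join $u_j$ to $u_{j+1}$ by a smooth path in $\cF$ for $0\le j\le n$.
The union $\cC$ of these paths is compact. Choose $0<\gamma<\delta$ such that
\be\label{eq:margin}
 \sigma(w)\subseteq[E_-+8\gamma,E_+-8\gamma],\qquad w\in\cC,
\ee
and an integer $\ell\ge2/\gamma$. Put $I_1=[E_-+5\gamma,E_+-5\gamma]$. For $j\ge3$ choose
$0<h_j\le\gamma$ so small that Lemma~\ref{lem:hide} for $(u_j,X_j,\kappa_j)$ allows $h=h_j$,
and that $J_j-[0,h_j]\subseteq\cE(u_j)$. Let
$$
 s_j=(\eta_j-4\gamma)/|h_j|\quad(j=1,2),\qquad s_j=1\quad(j\ge3).
$$
Now choose an even $N$ so large that the following two statements hold.
\begin{enumerate}
\item[(N1)] For each $j$ and $E\in J_j\cap I_1$, there is a subinterval of $[0,s_j]$ on which
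 $E-sh_j\in\cE(u_j)$ and $N\theta(E-sh_j,u_j)$ changes by at least $20\pi$.
\item[(N2)] The restriction of $\Delta+u_1+h_1$ to $N$ periods has an eigenvalue above $E_+$,
 and that of $\Delta+u_2+h_2$ has an eigenvalue below $E_-$.
\end{enumerate}
For $j\ge3$, (N1) can be achieved because $\theta'\ne0$. For $j=1$, note in addition that
$E-sh_1$, $0\le s\le s_1$, runs through all of $[\max\sigma(u_1)-\gamma,\max\sigma(u_1)]$.
The case $j=2$ is symmetric. (N2) holds for large $N$ since $\max\sigma(u_1+h_1)>E_+$ and
$\min\sigma(u_2+h_2)<E_-$.

\smallskip\noindent\emph{The barrier.}
Take $0<\kappa'\le\gamma$ with $(1+\kappa')^{2n+1}\le1+\kappa$. Let $x_j(s)$ be the words of
Lemma~\ref{lem:hide} for the data $X_j,\kappa_j,u_j,h_j,N,J_j,\kappa'$. Let $r_j$ be the word
of Lemma~\ref{lem:slow} for the path from $u_j$ to $u_{j+1}$. We use at least two steps, and
so many that each step has size at most $\gamma/\ell$ and the norm in that lemma is at most
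$1+\kappa'$ on $K$. Define
$$
 B=r_0\,x_1(0)\,r_1\,x_2(0)\cdots x_n(0)\,r_n,
$$
and let $B_j(s)$ be the word obtained by replacing $x_j(0)$ with $x_j(s)$. For $E\in Y^+$ write
$$
 a([B]_v)=\sqrt{\lambda(E)}\,\E^{i\alpha(E)},\qquad
 a([B_j(s)]_v)=\sqrt{\lambda_j(s,E)}\,\E^{i\alpha_j(s,E)},
$$
with continuous arguments such that $\alpha_j(0,\cdot)=\alpha$.

\begin{lemma}\label{lem:barrier}
 There is a finite union of compact intervals $Y'\subseteq Y$ with $\nu_v(Y')>1-2\delta$ such
 that $\lambda_j(s,\cdot)\le(1+\kappa)^2\lambda$ on $Y'$ for all $j$ and $s$, and
 $\|[B]_v\|\le1+\kappa$ on $K\cap Y'$.
\end{lemma}

\begin{proof}
 Write $B=B'x_j(0)B''$. Two applications of Lemma~\ref{lem:boole} give
 $$
  \|A(E,B')\|\,\|A(E,x_j(0))\|\,\|A(E,B'')\|\le64t_j^2\|A(E,B)\|
 $$
 outside intervals of total length at most $32/t_j$. Let $Y'$ be what remains of
 $\bigcap_jX_j$ after these intervals are removed for all $j$. The choice of $t_j$ gives
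 $\nu_v(Y')>1-2\delta$. On $Y'$, \eqref{eq:hide1} and the definition of $\kappa_j$ give
 $$
  \|[B_j(s)]_v-[B]_v\|\le\tfrac\kappa2\|[B]_v\|\le\kappa\sqrt\lambda,
 $$
 which implies the bound on $\lambda_j$. The last claim follows by multiplying the $n$ bounds
 \eqref{eq:hide2} and the $n+1$ bounds for the words $r_j$.
\end{proof}

\subsection{An admissible triple satisfying (i) and (ii)}

We first examine the right-hand side of \eqref{eq:trace}. For $\lambda\ge1$ and $d\in[0,\pi]$,
define continuous functions $\xi(\lambda,d)$ and $\beta(\lambda,d)$ by
$$
 \xi\mp\beta=\arccos\frac{\pm1-(\lambda-1)\cos d}{\lambda},
$$
and put
$$
 \Phi(\lambda,\zeta,d)=\lambda\cos(\zeta+\xi(\lambda,d))+(\lambda-1)\cos d.
$$
Since $\xi=\pi/2$ when $d=\pi/2$ or $\lambda=1$, we have
\be\label{eq:Phi}
 \Phi(\lambda,\zeta,\pi/2)=-\lambda\sin\zeta,\qquad\Phi(1,\zeta,d)=-\sin\zeta.
\ee

\begin{lemma}\label{lem:model}
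 If $\cos\zeta\ge0$ and $\lambda|\sin\zeta|<1$, then $|\Phi(\lambda,\zeta,d)|<1$ for all $d$.
 Moreover, for any $\lambda\ge1$ and $\zeta\in\R$, there are $d$ and arbitrarily small $y$
 such that $|\Phi(\lambda,\zeta+y,d)|<1$.
\end{lemma}

\begin{proof}
 Modulo $2\pi$, the set of $\zeta$ with $|\Phi|<1$ is the union of
 $$
  U_d=(-\beta,\beta)\quad\text{and}\quad U_d'=(-2\xi-\beta,-2\xi+\beta).
 $$
 From $2\sin\xi\sin\beta=\cos(\xi-\beta)-\cos(\xi+\beta)=2/\lambda$ we get
 $\beta\ge\arcsin(1/\lambda)$. This is the first claim.

 The union of the intervals $\overline{U_d'}$ over $d\in[0,\pi]$ is connected. For $d=\pi$ we
 have $\xi=\beta$, so $U_\pi'$ abuts $U_\pi$, which contains $0$. For $d=0$ we have
 $\xi+\beta=\pi$, so $U_0'$ abuts $U_0-2\pi$, which contains $-2\pi$. Hence the closures of
 these intervals cover $[-2\pi,0]$, and the second claim follows.
\end{proof}

By \eqref{eq:Phi} and uniform continuity, we may assume $\kappa$ so small in terms of $\delta$
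that, for all $d$,
\be\label{eq:old}
 |\Phi(\lambda,\zeta+y,d)|\le1-\delta^2/4\quad\text{if }
 1\le\lambda\le(1+\kappa)^4,\ |y|\le\kappa,\ |\cos\zeta|\ge\delta.
\ee
Put $\lambda^*=\max_{Y^+}\lambda(E)$, $y_0=\min(\kappa,1/(8\lambda^*))$, and
$\Lambda=[0,\pi]\times[-y_0,y_0]$. By Lemma~\ref{lem:model} and compactness, there is
$0<\eps_0<\delta^2/8$ such that for $1\le\lambda\le\lambda^*$
\begin{align}
 \max_{(d,y)\in\Lambda}|\Phi(\lambda,\zeta+y,d)|&<1-\eps_0
 &&\text{if }\cos\zeta\ge0,\ \lambda|\sin\zeta|\le\tfrac34,\label{eq:keep}\\
 \min_{(d,y)\in\Lambda}|\Phi(\lambda,\zeta+y,d)|&<1-\eps_0
 &&\text{for all }\zeta.\label{eq:sweep}
\end{align}

Choose $\iota\in\{0,1\}$ such that $n_k/p\equiv\iota\pmod2$ for infinitely many $k$. We use
Lemma~\ref{lem:phase} to introduce two kinds of correctors.

First, let $q^\pm(d,y)$ be a corrector for $v$ on $Y^+$, with parameter space
$\{\pm\}\times\Lambda$ and phases
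$$
 \chi^-=\tfrac12\big(\xi(\lambda(E),d)+y-d\big),\qquad\chi^+=\chi^-+d-\iota\,\theta(E,v).
$$
The two signs share their length and their function $\Theta$, which we call $\Theta_0$.

Second, let $1\le j\le n$. By the choice of $J_j$, there are arbitrarily small $\tau_j\in\R$
with $J_j\cap\cB(v+\tau_j)=\emptyset$ and $Y^+\subseteq\cE(v+\tau_j)$. Take a continuous
function $\phi_j$ equal to $1$ on $Y$ and to $0$ on $J_j$. Let $q_j(s)$, $s\in[0,1]$, be a
corrector for $v+\tau_j$ on $Y^+\cup J_j$, with phase $\phi_j\cdot(\alpha-\alpha_j(s,\cdot))$
on $Y^+$ and $0$ on $J_j$. Denote its function $\Theta$ by $\Theta_j$. Put
$Q=q_1(0)\cdots q_n(0)$, and let $Q_j(s)$ be obtained by replacing $q_j(0)$ with $q_j(s)$.

For $M\ge1$ define
\begin{align*}
 W(d,y)&=B\,Q\,q^-(d,y)\,v^M\;B\,Q\,q^+(d,y)\,v^{M+\iota},\\
 W_j(s)&=B_j(s)\,Q_j(s)\,q^-(\tfrac\pi2,0)\,v^M\;B_j(s)\,Q_j(s)\,q^+(\tfrac\pi2,0)\,v^{M+\iota},
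\end{align*}
and let $v'=W(\frac\pi2,0)=W_j(0)$. On $Y^+$ put
$$
 \zeta(E)=2M\theta(E,v)+2\alpha(E)+2\sum_{j=0}^n\Theta_j(E).
$$
For $E\in Y^+$, the matrix $[v^M]_v$ is exactly the rotation by $M\theta$, and the matrices
$[B_j(s)]_v$ have a bound that is already fixed. The matrices $[q^\pm]_v$ and $[q_j]_v$ are
as close as we wish to the prescribed rotations once the $\tau_j$ and the accuracies are
small. Hence, by \eqref{eq:trace}, we can choose these so that for all $M$ and all values of
the parameters
\begin{align}
 |\tfrac12D(E,W(d,y))-\Phi(\lambda(E),\zeta(E)+y,d)|&\le\eps_0,&&E\in Y^+,\label{eq:D1}\\
 |\tfrac12D(E,W_j(s))-\Phi(\lambda_j(s,E),\zeta(E),\tfrac\pi2)|&\le\eps_0,&&E\in Y.\label{eq:D2}
\end{align}
We also require that the $|\tau_j|$ and the accuracies are at most $\gamma/2$, and that on $Y^+$
each of $[q^\pm]_v$ and $[q_j]_v$ has norm at most $(1+\kappa)^{1/(2n+2)}$.

Only $M$ remains to be chosen. The length of $v'$ is $p'=(2M+2M_0+\iota)p$ with a fixed integer
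$M_0$. So $p'\in\cN$ for infinitely many $M$, and we consider only such $M$. Define
$K'=K'_1\cup K'_2$ by
\begin{align*}
 K'_1&=\{E\in K\cap Y':\ |\cos\zeta(E)|\ge\delta\},\\
 K'_2&=\{E\in Y':\ \cos\zeta(E)\ge0,\ \lambda(E)|\sin\zeta(E)|\le\tfrac34\}.
\end{align*}

\begin{lemma}\label{lem:words}
 Every word $w=W(d,y)$ or $w=W_j(s)$ satisfies $\|w-v'\|\le2\delta$ and $K'\subseteq\cE(w)$.
 The spectra of $W(d,y)$ and of $W_j(s)$, $j\ge3$, lie in $I_1$. Moreover,
 $\min\sigma(W_1(s))\ge E_-+5\gamma$ for all $s$, and $\max\sigma(W_1(s))<E_+$ for $s\le s_1$.
 The symmetric statements hold for $W_2(s)$.
\end{lemma}

\begin{proof}
 The norm bound holds since $|h_j|\le2\delta$ and all accuracies are at most $\gamma$. The
 inclusion $K'\subseteq\cE(w)$ follows from \eqref{eq:D1}, \eqref{eq:D2}, and
 Lemma~\ref{lem:barrier}. Indeed, on $K'_1$ we have $\lambda,\lambda_j\le(1+\kappa)^4$ and use
 \eqref{eq:old}. On $K'_2$ we use \eqref{eq:keep} for $W(d,y)$, and
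 $\lambda_j|\sin\zeta|\le\frac34(1+\kappa)^2<1-\eps_0$ for $W_j(s)$.

 Each of our words arises from a concatenation of words in $\cC$ in which cyclically
 consecutive ones differ by at most $\gamma/\ell$. To this one adds a perturbation of size at
 most $\gamma$ and, for $j=1,2$, the shift $sh_j$ on the two stretches $u_j^N$. Apart from the
 latter shift, the potential on any $\ell$ consecutive sites is thus within $2\gamma$ of the
 periodic potential given by any of the words of $\cC$ that these sites meet. So
 \eqref{eq:margin} and Lemma~\ref{lem:local} give the inclusion in $I_1$.

 The shift $sh_1\ge0$ preserves the lower bound. Comparing with $u_1$ wherever the $\ell$ sites
 meet $u_1^N$, we get
 $$
  \max\sigma(W_1(s))\le\max(E_+-5\gamma,\ E_+-\eta_1+sh_1+3\gamma).
 $$
 This is less than $E_+$ for $s\le s_1$.
\end{proof}

Let $\cF'$ be the connected component containing $v'$ of the open set
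$$
 \{w\in\R^{p'}:\ \|w-v'\|<3\delta,\ K'\subseteq\cE(w),\ \sigma(w)\subseteq I_0\}.
$$
Then (A1) holds. We have $\diam\cF'\le6\delta$ and $\|v'-v\|\le\diam\cF+\gamma$, which is (i).
Property (ii) holds for large $M$, because $v'$ and $v$ differ at a bounded number of sites per
period $p'$.

\begin{proof}[Proof of (A2)]
 By Lemma~\ref{lem:words}, $\cF'$ contains all $W(d,y)$ and all $W_j(s)$ with $s\le s_j$. Let
 $E\in S\cap I_0$. If $E\in Y^+$, then \eqref{eq:sweep} and \eqref{eq:D1} give
 $E\in\cE(W(d,y))$ for some $(d,y)$.

 Suppose that $E>E_+-5\gamma$. The continuous function $\max\sigma(W_1(s))$ is less than $E$
 at $s=0$ and exceeds $E_+$ at $s=1$, by (N2). Up to and including the first $s$ at which it
 equals $E$, the word $W_1(s)$ stays in $\cF'$. The case $E<E_-+5\gamma$ is symmetric.

 By \eqref{eq:cover}, it remains to treat $E\in J_j\cap I_1$. Let $s$ run through the interval
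 given by (N1). The path $A(E,W_j(s))$ is a product of at most $13$ paths, of which all but six
 are constant. Two of the six equal $A(E,(u_j+sh_j)^N)$. This path is conjugate to the rotation
 by $N\theta(E-sh_j,u_j)$, so it has $|\wind|>18\pi$. The other four come from $q_j(s)$ and from
 the corrector in $x_j(s)$. Their phases vanish on $J_j$, so each has $|\wind|<3\pi$. By
 \eqref{eq:wind},
 $$
  |\wind A(E,W_j(\cdot))|>36\pi-12\pi-12\pi>\pi.
 $$
 Hence $D(E,W_j(s))=0$ for some $s\le s_j$.
\end{proof}

\subsection{Ensuring (iii) and (iv)}

We call a site \emph{regular} if it lies, modulo $p'$, in one of the stretches $v^M$ and
$v^{M+\iota}$ of $v'$. For large $M$, the proportion of sites that are not regular is at most
$\delta$.

\begin{proof}[Proof of Property (iii)]
 Let $E\in K'_1$. By Lemma~\ref{lem:barrier}, \eqref{eq:old}, and \eqref{eq:D1},
 $$
  \|[v']_v\|\le(1+\kappa)^3,\qquad|\tr[v']_v|\le2-\delta^2/4.
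 $$
 The matrix $U=P(E,v)^{-1}P(E,v')$ is the upper triangular matrix with positive diagonal that
 conjugates $[v']_v$ to a rotation. It depends continuously on $[v']_v$, and equals $\Id$ when
 $[v']_v$ is a rotation. By compactness, $\|U\|\le1+\delta$ if $\kappa$ is small in terms of
 $\delta$. This is the last condition on $\kappa$.

 Let $m=kp+r$, with $0\le r<p$, be a regular site in $[0,p')$. Then
 $$
  A_m(E,v')P(E,v')=A_r(E,v)P(E,v)\,GU,
 $$
 where $G=P(E,v)^{-1}A_{kp}(E,v')P(E,v)$ has norm at most $(1+\kappa)^3\le1+\delta$. Since
 $\|(GU)^{-1}\|=\|GU\|$, formula \eqref{eq:rho} gives
 \be\label{eq:density}
  \rho_{v'}(m,E)\ge(1+\delta)^{-4}\rho_v(m,E)\ge(1-4\delta)\rho_v(m,E).
 \ee

 The function $\zeta-2M\theta$ is continuous and independent of $M$, and $\theta'\ne0$. By the
 Riemann--Lebesgue lemma, $\int_{Y'}\E^{ik\zeta}\,d\nu_v\to0$ as $M\to\infty$ for every integer
 $k\ne0$. So $\zeta$ becomes equidistributed modulo $2\pi$, and for large $M$ the set
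 $\{E\in Y':\ |\cos\zeta|<\delta\}$ has $\nu_v$-measure at most $2\delta$. Thus
 $\nu_v(K\setminus K'_1)\le4\delta$. The sites that are not regular contribute at most $\delta$
 to the norm in (iii), the energies in $K\setminus K'_1$ at most $4\delta$, and the rest at most
 $4\delta$ by \eqref{eq:density}. This proves (iii) with $9\delta$.
\end{proof}

\begin{proof}[Proof of Property (iv)]
 By (iii), $\nu_{v'}(K'\cap K)\ge\nu_v(K)-9\delta$. Independently of $M$, choose finitely many
 disjoint compact intervals in $Y'\setminus K$ of total $\nu_v$-measure at least
 $1-\nu_v(K)-3\delta$. Let $J$ be one of them.

 By \eqref{eq:rho}, the interval $\zeta(J)$ has length at least $2\pi Mp\,\nu_v(J)-O(1)$. So it
 contains $[-\frac\pi2,\frac\pi2]+2\pi k$ for at least $Mp\,\nu_v(J)-O(1)$ integers $k$. For each
 such $k$, take a subinterval of $J$ that $\zeta$ maps onto $[-\frac\pi2,\frac\pi2]+2\pi k$,
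 sending endpoints to endpoints. These subintervals are disjoint.

 By \eqref{eq:D1}, $|\frac12D(E,v')+\lambda\sin\zeta|\le\frac14$. At the two endpoints of each
 subinterval, $D(\cdot,v')$ therefore has opposite signs and modulus greater than $1$. In
 between there is an interval on which $|D(\cdot,v')|\le1$ and both values $\pm1$ are attained.
 On it $\cos\zeta\ge0$ and $\lambda|\sin\zeta|\le\frac34$, so it is contained in $K'_2$. The
 angle $\theta(\cdot,v')$ changes by $\pi/3$ across it, so its $\nu_{v'}$-measure is $1/(3p')$
 by \eqref{eq:rho}. Consequently,
 $$
  \nu_{v'}(K'\cap J)\ge\frac{Mp\,\nu_v(J)-O(1)}{3p'}\longrightarrow\frac{\nu_v(J)}6
  \qquad(M\to\infty).
 $$
 Summing over $J$, we obtain for large $M$
 $$
  \nu_{v'}(K')\ge\nu_v(K)+\tfrac16(1-\nu_v(K))-11\delta.
 $$
 This proves (iv), and with it Proposition~\ref{prop:step}.
\end{proof}

\section{Proof of Theorems~\ref{thm:dense} and~\ref{thm:ae}}

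\begin{proof}[Proof of Theorem~\ref{thm:dense}]
 Let $v$ be a word of length $p\in\cN$ and let $r>0$. Put $E_-=\min\sigma(v)-r$,
 $E_+=\max\sigma(v)+r$, and
 $$
  S=[E_-,E_-+r]\cup\sigma(v)\cup[E_+-r,E_+],\qquad\cF=\{w\in\R^p:\ \|w-v\|<r\}.
 $$
 The spectra of the words $v+t$, $|t|<r$, cover $S\cap I_0$, so $(\cF,v,\emptyset)$ is
 admissible. Apply Lemma~\ref{lem:limit} with $\delta<r$ so small that Lemma~\ref{lem:stable}
 gives $|\cZ\setminus\sigma(v)|<r$. Then $\|f-v\|\le4r$, the spectrum contains $S$, and it is
 almost surely purely absolutely continuous. By \eqref{eq:kotani}, $\cZ$ is dense in
 $\Sigma_f$. By Lemma~\ref{lem:usc}, $L$ is discontinuous on $S\setminus\cZ$, which has measure
 at least $|S\setminus\sigma(v)|-r=r$. Since $v$ and $r$ were arbitrary, these $f$ are dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
 Take $S=I$. Let $(\cF,v,\emptyset)$ be admissible of period $p$, and let $\delta>0$. By
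 Lemma~\ref{lem:thin}, there is a word $\tilde v$ arbitrarily close to $v$ with
 $|\sigma(\tilde v)|<\delta$. We may assume that its length $\tilde p\in\cN$ is a multiple of
 $p$. Let $\tilde\cF$ be the component containing $v$ of
 $$
  \{w\in\R^{\tilde p}:\ \|w-v\|<\diam\cF+\delta,\ \sigma(w)\subseteq I_0\}.
 $$
 It contains $\cF$, as well as a ball around $v$ whose radius does not depend on $\tilde p$. So
 $(\tilde\cF,\tilde v,\emptyset)$ is admissible if $\tilde v$ is close enough to $v$, and
 $\diam\tilde\cF\le2\diam\cF+2\delta$.

 Start from the initial triple in the proof of Theorem~\ref{thm:main}, and alternate this step
 with Proposition~\ref{prop:step}, always replacing $K'$ by $\emptyset$. We obtain words
 $\tilde v_k$ with $|\sigma(\tilde v_k)|<1/k$. Let the errors decrease so fast that $\tilde v_k$
 converges uniformly to some $f$, and that $\|f-\tilde v_k\|_{L^1}$ is small enough for
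 Lemma~\ref{lem:stable} with $\eps=1/k$ for every $k$. This is possible by (i) and (ii). As in
 Lemma~\ref{lem:limit}, $\Sigma_f=I$. Moreover $|\cZ|<2/k$ for all $k$, so $|\cZ|=0$.

 The sets $\sigma(\tilde v_k)$ converge to $I$ in the Hausdorff metric. Their components have
 length less than $1/k$, and each contains a point where $L<1/k$. Hence each open set $\{L<1/l\}$
 is dense in $I$, and by Baire's theorem so is $\cZ$. By Lemma~\ref{lem:usc}, $L$ is
 discontinuous at every point of $I\setminus\cZ$.
\end{proof}

\end{document}
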